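\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{tcolorbox}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{openproblem}[theorem]{Open Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\prev}{\operatorname{prev}}
\newcommand{\miss}{\operatorname{miss}}
\newcommand{\side}{\operatorname{side}}
\newcommand{\tm}{\operatorname{time}}

\title{The Approximability of Multi-Level Lot Sizing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an acyclic bill of materials, a setup cost for each item, nonnegative echelon holding costs, and demands over $T$ periods, the uncapacitated multi-level lot-sizing problem (MLLS) asks for a cheapest production plan. Constant factor approximations are known when demand is constant, when there is a single end item, and for distribution systems of bounded depth.

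We show that these guarantees do not extend to the general problem, and we determine its approximability. Specifically:
\begin{itemize}
\item MLLS is NP-hard to approximate within any constant factor, even when all costs are stationary;
\item when holding costs may depend on the period, MLLS is NP-hard to approximate within $c\log\log T$, for an absolute constant $c>0$;
\item MLLS has a randomized $O(\log\log T)$-approximation algorithm, for every product structure.
\end{itemize}
The lower bounds use no joint setup costs and no capacities. They rely on the Unique Games Conjecture, a proof of which was announced in 2026.
\end{abstract}

\section{Introduction}

A \emph{bill of materials} is an acyclic digraph on a set $V$ of \emph{items}. Each arc $uv$ has a \emph{multiplicity} $a_{uv}>0$: producing one unit of $v$ consumes $a_{uv}$ units of $u$. Time is divided into periods $[T]=\{1,\dots,T\}$, and a demand $d_{vt}\ge0$ for item $v$ must be met in period $t$. Production is instantaneous and uncapacitated, and there is no initial stock.

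We pay a \emph{setup cost} $K_v\ge 0$ for every period in which $v$ is produced. We pay a \emph{holding cost} $h_{vr}$ for every unit of $v$ carried from period $r-1$ to period $r$. Throughout, we make the usual assumption that an item costs at least as much to hold as its components. That is, the \emph{echelon holding costs}~\cite{CS60} satisfy
\[
e_{vr}=h_{vr}-\sum_u a_{uv}h_{ur}\ \ge\ 0 .
\]
The \emph{multi-level lot-sizing problem}, MLLS, is to meet all demands at minimum total cost. An instance is \emph{stationary} if $h_{vr}$ does not depend on $r$. This is the basic optimization problem of material requirements planning, and it contains several classical inventory models.

\begin{example}[\textsc{Assembly}]
The bill of materials is a tree directed toward its root, and only the root has demand.
\end{example}

\begin{example}[\textsc{Distribution}]
The bill of materials is a tree directed away from its root, and the items represent one product at different locations. A star gives the one-warehouse multi-retailer problem.
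\end{example}

\paragraph{Exact Minimization}
Dynamic programming solves the single-item problem~\cite{WW58} and serial systems~\cite{Zan69}. Arkin, Joneja and Roundy~\cite{AJR89} proved NP-hardness for distribution systems and for general product structures. General instances are commonly treated by heuristics; see~\cite{BHG12} and its references.

\paragraph{Approximation}
For constant demand rates over an infinite horizon, Roundy~\cite{Rou86} found policies within about $2\%$ of optimal for every acyclic product structure. For demand that varies over time, constant factors are known in special cases. Roundy~\cite{Rou93} obtained a factor $2$ when external demand occurs for a single item. Levi, Roundy and Shmoys~\cite{LRS06} gave a primal-dual $2$-approximation for assembly systems. Levi \emph{et al.}~\cite{LRSS08} gave a $1.8$-approximation for the one-warehouse multi-retailer problem. For its extension to $k$ echelons, Stauffer~\cite{Sta18} obtained a factor $k$ under monotone holding costs.

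Another line of work keeps a single level and lets the setup cost depend on the set of items ordered together. For submodular costs, Bosman and Olver~\cite{BO20} gave an $O(\log\log T)$-approximation, improving on Nagarajan and Shi~\cite{NS16}. That model has no precedence between items.

For general product structures with several end items and varying demand, we know of no earlier constant factor algorithm, and of no earlier result excluding one.

\subsection{Our Contributions}

\begin{tcolorbox}[colback=white]
{\sc Approximating Multi-Level Lot Sizing:}
\begin{quote}
\emph{Input:} A bill of materials, and rational costs and demands listed for each period.\\
\emph{Output:} A feasible production plan of cost at most $\varrho\cdot\OPT$, with $\varrho$ as small as possible.
\end{quote}
\end{tcolorbox}

Our first result shows that $\varrho$ cannot be a constant, even for stationary costs.

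\begin{theorem}[Stationary costs]\label{thm:stat}
Assume the Unique Games Conjecture. For every constant $\varrho$, it is NP-hard to approximate stationary MLLS within a factor $\varrho$.
\end{theorem}

The next two results show that the best ratio for MLLS is $\Theta(\log\log T)$.

\begin{theorem}[Lower bound]\label{thm:lower}
Assume the Unique Games Conjecture. There is $c>0$ such that, for every sufficiently large fixed $T$, it is NP-hard to approximate MLLS with $T$ periods within a factor $c\log\log T$.
\end{theorem}

\begin{theorem}[Upper bound]\label{thm:upper}
MLLS has a randomized polynomial-time $O(\log\log T)$-approximation algorithm.
\end{theorem}

The ratio in Theorem~\ref{thm:upper} does not depend on the number of items or levels. A proof of the Unique Games Conjecture~\cite{Kho02} appears in a recent preprint~\cite{Ope26}. Given that result, the assumption in the first two theorems can be deleted.

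Both bounds come from one question: how can we round a distribution over periods to a single period, monotonically, while using few distinct periods? Section~\ref{sec:round} gives such a rounding, and Section~\ref{sec:alg} turns it into an algorithm. Section~\ref{sec:gap} gives the matching lower bound for monotone roundings. Sections~\ref{sec:hard} and~\ref{sec:stat} turn that bound into hardness. The main obstacle there is that the only way to share a setup is to share an item, and a shared item connects each of its components to each of its users. We choose the multiplicities so that all harmful connections carry negligible weight.

\paragraph{Related techniques}
Comparing cumulative variables with a shared random threshold is a standard way to preserve order constraints; see~\cite{BTV99}, and~\cite{RRS19} for minimum cost homomorphisms. Truncated geometric variables are used in a similar spirit in graph decompositions~\cite{LS93}. Replacing holding costs by time windows at a constant loss follows~\cite{NS16}, and a binary hierarchy of periods is also used in~\cite{BO20}. Our algorithm follows the round-or-cut scheme~\cite{CFLP00}. The reduction follows the general method of converting fractional solutions into long code tests~\cite{KMTV11}; Svensson~\cite{Sve13} used such tests on acyclic digraphs. The only analytic tool we need is a theorem of Dinur, Mossel and Regev~\cite{DMR09}.

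\section{Definitions and Preliminaries}

A \emph{schedule} $S$ assigns a set $S_v\subseteq[T]$ of setup periods to each item. Its setup cost is $K(S)=\sum_vK_v|S_v|$. For $0\le t\le T$, let $\prev_v(t)$ be the largest element of $S_v\cup\{0\}$ that is at most $t$. For a directed path $P=(v_1,\dots,v_m)$ with $m\ge1$, let $a(P)$ be the product of its multiplicities, and let
\[
\pi_P(t)=\prev_{v_1}(\prev_{v_2}(\cdots\prev_{v_m}(t)\cdots)).
\]
We allow parallel arcs, since they can be merged by adding their multiplicities.

\begin{definition}
A schedule \emph{serves} a triple $(P,r,t)$ if $\pi_P(t)\ge r$. Equivalently, there are periods $r\le s_1\le\dots\le s_m\le t$ with $s_i\in S_{v_i}$. If $2\le r\le t$, the triple is a \emph{requirement}, of \emph{weight} $e_{v_1r}\,a(P)\,d_{v_mt}$. We write $H(S)$ for the total weight of the requirements that $S$ does not serve.
\end{definition}

The following is the usual echelon accounting.

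\begin{lemma}\label{lem:cost}
The demands can be met using the setups $S$ if and only if $\pi_P(t)\ge1$ whenever $d_{v_mt}>0$. In that case the minimum holding cost is $H(S)$.
\end{lemma}

\begin{proof}
The demand $d_{v_mt}$ needs $a(P)d_{v_mt}$ units of $v_1$ by way of $P$. These units must be produced no later than $\pi_P(t)$. Producing everything as late as possible, with no surplus, attains all these bounds at once. The holding cost charges $e_{ur}$ for every unit of $u$ present between periods $r-1$ and $r$, either by itself or inside another item. Summing over $P$, $t$ and $\pi_P(t)<r\le t$ gives $H(S)$.
\end{proof}

Thus MLLS is to minimize $K(S)+H(S)$ over feasible schedules. A schedule with $1\in S_v$ for all $v$ is always feasible.

For a nonnegative vector $z$ on $[T]$, we write $z(I)=\sum_{s\in I}z_s$ and $|z|=z([T])$. For intervals we abbreviate this to $z[a,b]$ or $z(a,b]$. For probability distributions on $[T]$, we write $x\preceq x'$ if $x[1,t]\ge x'[1,t]$ for all $t$.

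A \emph{unique game} is a loopless multigraph on a vertex set $W$, without isolated vertices, with a permutation of a label set $[R]$ on each oriented edge. Reversing an edge inverts its permutation. A labeling satisfies $ww'$ if the permutation maps the label of $w$ to the label of $w'$. The \emph{value} is the largest fraction of edges that a labeling satisfies. We use the Unique Games Conjecture in the following form~\cite{Kho02,Ope26}.

\begin{quote}
(UG) For all $\delta,\gamma\in(0,1/2)$ there are $R$ and a polynomial-time reduction from \textsc{3Sat} to unique games with $R$ labels, which maps satisfiable formulas to games of value at least $1-\delta$ and unsatisfiable formulas to games of value at most $\gamma$.
\end{quote}

For a function $f$ from a uniform product space to $[0,1]$, let $I_i^{\le k}(f)$ be the degree-$k$ influence of coordinate $i$, as defined in~\cite{DMR09}. These numbers are nonnegative, are permuted along with the coordinates, and satisfy $\sum_iI_i^{\le k}(f)\le k$.

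\begin{theorem}[{\cite[Theorem 3.1]{DMR09}}]\label{thm:dmr}
Let $Q$ be a symmetric, irreducible, aperiodic Markov matrix on a finite set $\Sigma$, and let $\varepsilon>0$. There are $\eta_0,\kappa>0$ and $k$ such that the following holds for every $R$. If $f,g:\Sigma^R\to[0,1]$ have means at least $\varepsilon$, and $\min\{I_i^{\le k}(f),I_i^{\le k}(g)\}<\kappa$ for all $i$, then $\E[f\cdot Q^{\otimes R}g]\ge\eta_0$.
\end{theorem}

The statement in~\cite{DMR09} gives an explicit Gaussian lower bound, up to an arbitrarily small error. That bound is positive and increases with the two means, which yields the form above.

\section{Rounding for Distributions over Periods}\label{sec:round}

By adding idle periods, assume $T=2^D-1$. Put $k=1+\lceil\log_2D\rceil$, so $k=O(\log\log T)$. Arrange $[T]$ as a complete binary search tree, and let $I_m$ be the interval formed by the subtree of $m$. For each node $m$, independently choose $J_m\in\{0,\dots,k-1\}$ with $\Pr[J_m\ge j]=2^{-j}$, and define the threshold
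\[
\theta_m=\frac{k-J_m}{3k}\in\Big[\frac1{3k},\frac13\Big].
\]

To round a distribution $x$, start at the root. At node $m$, go right if $x[1,m]<\theta_m$, go left if $x[m,T]<\theta_m$, and otherwise stop and set $\varphi(x)=m$. The first two cases cannot both occur. If the search reaches $m$, then $x$ has mass less than $1/3$ on each side of $I_m$, so $x(I_m)>1/3$. In particular, the search stops if it reaches a leaf.

For a vector $z\ge0$, call $m$ \emph{heavy} if $z(I_m)\ge1/3$. Let $\mathcal S(z)$ be the set of heavy nodes $m$ such that
\begin{align*}
\theta_m&<\theta_\ell+z(\ell,m]&&\text{for every ancestor $\ell<m$, and}\\
\theta_m&<\theta_\ell+z[m,\ell)&&\text{for every ancestor $\ell>m$.}
\end{align*}

\begin{lemma}\label{lem:round}
For every choice of the thresholds:
\begin{enumerate}
\item[(a)] $\varphi(x)$ lies between the smallest and largest periods in the support of $x$;
\item[(b)] if $x\preceq x'$, then $\varphi(x)\le\varphi(x')$;
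\item[(c)] if $x\le z$ coordinatewise, then $\varphi(x)\in\mathcal S(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because the thresholds are positive. For (b), at any node, if $x$ goes right then so does $x'$, and if $x'$ goes left then so does $x$. Hence $\varphi(x)\le m\le\varphi(x')$ for the last node $m$ common to both searches. For (c), let $m=\varphi(x)$. Then $m$ is heavy. The search went right at every ancestor $\ell<m$, so $\theta_m\le x[1,m]<\theta_\ell+z(\ell,m]$. The other ancestors are symmetric.
\end{proof}

\begin{lemma}\label{lem:size}
For every $z\ge0$, we have $\E|\mathcal S(z)|\le33k|z|$.
\end{lemma}

\begin{proof}
The heavy nodes, if any, form a subtree containing the root. Its leaves have disjoint intervals, so their number $p$ is at most $3|z|$. Partition this subtree into $p$ downward paths, each ending in one of its leaves.

Let $m$ be a node of a path other than the last, and let $m'$ be its child off the path. Put $\side(m)=\{m\}\cup I_{m'}$ and $b_m=\min\{1/3,z(\side(m))\}$. If $m'$ is heavy, it starts another path, which happens at most $p$ times. The remaining sets $\side(m)$ are pairwise disjoint. Therefore
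\begin{equation}\label{eq:b}
\sum_mb_m\le p/3+|z|\le2|z|.
\end{equation}

Fix one path, and let $m_1<\dots<m_n$ be the nodes at which it turns right. Then $n\le D$, and $(m_{i-1},m_i]=\side(m_i)$ for $i\ge2$. Define
\[
\lambda_0=\tfrac13,\qquad \lambda_i'=\min\{\tfrac13,\lambda_{i-1}+b_{m_i}\},\qquad \lambda_i=\min\{\lambda'_i,\theta_{m_i}\}.
\]
By induction, $\lambda_i'$ is the minimum of $1/3$ and the numbers $\theta_{m_j}+z(m_j,m_i]$ for $j<i$. So $m_i\in\mathcal S(z)$ implies $\theta_{m_i}\le\lambda'_i$.

Condition on $\lambda'_i$, which is independent of $\theta_{m_i}$. If $\lambda'_i<2/(3k)$, the event $\theta_{m_i}\le\lambda'_i$ has probability at most $2^{1-k}\le1/D$. Otherwise, given this event, we have $\theta_{m_i}\le\lambda_i'-1/(3k)$ with probability $1/2$. Hence
\[
\Pr[m_i\in\mathcal S(z)]\le 1/D+6k\,\E[\lambda_i'-\lambda_i].
\]
Since $\lambda_i'-\lambda_i\le\lambda_{i-1}-\lambda_i+b_{m_i}$, these probabilities sum to at most $1+2k+6k\sum_ib_{m_i}$. Left turns are symmetric. Adding the last node of each path and using~\eqref{eq:b}, we get
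\[
\E|\mathcal S(z)|\le p(3+4k)+12k|z|\le33k|z|.\qedhere
\]
\end{proof}

\section{Approximation for General Product Structures}\label{sec:alg}

A fractional schedule is a nonnegative vector $y=(y_{vs})$ indexed by $V\times[T]$; we write $y_v$ for the row of item $v$. A \emph{staircase} for a requirement $(P,r,t)$, with $P=(v_1,\dots,v_m)$, is a nondecreasing map $\sigma:[r,t]\to[m]$. We identify it with the set of pairs $(v_{\sigma(s)},s)$ and write $y(\sigma)$ for the sum of $y$ over this set. A staircase minimizing $y(\sigma)$ can be found by dynamic programming.

\begin{lemma}\label{lem:stair}
Consider a requirement $(P,r,t)$.
\begin{enumerate}
\item[(a)] If a schedule with indicator vector $y$ serves it, then $y(\sigma)\ge1$ for all its staircases.
\item[(b)] If $z\ge0$ and $z(\sigma)\ge1$ for all its staircases, then the schedule $S_v=\mathcal S(z_v)$, formed with the same thresholds for all items, serves it.
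\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $s_1\le\dots\le s_m$ be setups serving the requirement, and take the least $i$ with $\sigma(s_i)\le i$. If $i>1$, then $\sigma(s_i)\ge\sigma(s_{i-1})\ge i$. So $\sigma(s_i)=i$ in all cases, and $\sigma$ contains $(v_i,s_i)$.

(b) For $s\in[r,t]$, let $F_i(s)$ be the minimum of $1$ and of $z(\sigma)$ over all nondecreasing maps $\sigma:[r,s]\to[i]$. Put $F_i(r-1)=0$. Restricting a map, or extending it by the value $i$, shows that
\[
F_i(s-1)\le F_i(s)\le F_i(s-1)+z_{v_is}.
\]
Also $F_{i+1}\le F_i$ and $F_i(t)=1$. Thus the $F_i$ are the distribution functions of distributions $x_1\preceq\dots\preceq x_m$ on $[r,t]$ with $x_i\le z_{v_i}$. By Lemma~\ref{lem:round}, the periods $\varphi(x_i)$ serve the requirement.
\end{proof}

There may be exponentially many requirements, but we can compute $H(S)$ and sample from its terms. Let $g_{vr}(t)$ be the sum of $e_{v_1r}\,a(P)$ over the paths $P$ that end in $v$ and have $\pi_P(t)<r$. Then
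\[
g_{vr}(t)=e_{vr}\mathbf 1[\prev_v(t)<r]+\sum_ua_{uv}\,g_{ur}(\prev_v(t)),\qquad
H(S)=\sum_v\sum_{2\le r\le t}d_{vt}\,g_{vr}(t).
\]
All these numbers have polynomial bit length. By choosing a term of each sum with probability proportional to its value, we sample an unserved requirement with probability proportional to its weight.

Delete all items that have no path to a positive demand. Every remaining item is set up at least once, and setting up everything in every period has no holding cost. So $K_0\le\OPT\le TK_0$, where $K_0=\sum_vK_v$. We may assume $K_0>0$. We run Algorithm~\ref{alg} for each $Z=2^iK_0$ with $0\le i\le\lceil\log_2T\rceil$, and output the cheapest schedule found. If none is found, we set up everything in every period.

\begin{algorithm}[ht]
\caption{Approximation for MLLS with a guess $Z$}\label{alg}
\begin{algorithmic}[1]
\State $n\gets|V|T$ and $y\gets0$
\For{$64n^2$ iterations}
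  \If{$\sum_vK_v|y_v|>2Z$}
    \State $b_{vs}\gets-K_v/Z$ for all $v,s$\label{line:budget}
  \Else
    \State Sample thresholds until $\sum_vK_v|\mathcal S(2y_v)|\le264kZ$\label{line:sample}
    \State $S_v\gets\{1\}\cup\mathcal S(2y_v)$ for all $v$
    \If{$H(S)\le4Z$} \Return $S$ \EndIf
    \State Sample an unserved requirement with probability proportional to its weight
    \State $b\gets$ the indicator vector of a staircase $\sigma$ for it that minimizes $y(\sigma)$\label{line:cut}
  \EndIf
  \State $y\gets y+b/(4n)$, with every coordinate then clipped to $[0,1]$
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Analyzing the Approximation Ratio}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:size}, the sum in Line~\ref{line:sample} has expectation at most $132kZ$. Each trial therefore succeeds with probability at least $1/2$, and the expected running time is polynomial.

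Consider a guess with $\OPT\le Z\le2\,\OPT$. Any returned schedule is feasible and costs at most $(264k+5)Z=O(\log\log T)\cdot\OPT$. It remains to show that a schedule is likely to be returned.

Let $y^*$ be the indicator vector of an optimal schedule $S^*$. We claim that every update satisfies $\E\langle b,y^*-y\rangle\ge1/4$, conditionally on the past. In Line~\ref{line:budget} the inner product is at least $1$. In Line~\ref{line:cut} we have $y(\sigma)<1/2$, by Lemma~\ref{lem:stair}(b) applied to $2y$. Moreover, $S^*$ fails to serve the sampled requirement with probability at most $H(S^*)/H(S)\le1/4$. By Lemma~\ref{lem:stair}(a), $\E\,y^*(\sigma)\ge3/4$, and the claim follows.

We always have $\|b\|^2\le n$, and clipping does not increase the distance to $y^*$. Hence each update decreases $\|y-y^*\|^2$ in expectation by at least
\[
\frac{2}{4n}\cdot\frac14-\frac{n}{16n^2}=\frac1{16n}.
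\]
This quantity is nonnegative and initially at most $n$, so the expected number of updates is at most $16n^2$. By Markov's inequality a schedule is returned with probability at least $3/4$. A time limit and independent repetitions give worst-case polynomial time and exponentially small failure probability.
\end{proof}

\section{A Lower Bound for Monotone Rounding}\label{sec:gap}

Fix an integer $q\ge4$, and put $p=q+1$ and $n=3p+1$. For an integer $L$, let $X$ be the set of nondecreasing tuples $x=(x_0,\dots,x_q)$ over $[L]$, ordered coordinatewise. From now on, $y$ denotes a nondecreasing sequence $(y_1,\dots,y_{4p})$ over $[L]$. Its \emph{windows} are the tuples $y^j=(y_j,\dots,y_{j+q})$ for $j\in[n]$. Note that $y^1\le\dots\le y^n$.

\begin{definition}
A \emph{selector} is a monotone map $\varphi:X\to[L]$ with $x_0\le\varphi(x)\le x_q$ for all $x$.
\end{definition}

Taking every $q$-th entry of $y$ hits all its windows with at most five periods. A selector needs many more.

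\begin{lemma}\label{lem:gap}
There are an integer $L$ with $\log\log L=O(q)$ and a finite multiset $Y$ of sequences such that, for every selector $\varphi$ and a uniformly random $y\in Y$,
\[
\E\,\big|\{\varphi(y^1),\dots,\varphi(y^n)\}\big|\ge q.
\]
\end{lemma}

\begin{proof}
Put $B=4p^2$, $D=p\,2^{2p+1}$, $\ell=D+2^{2p+1}$ and $L=(B+1)^\ell+1$. Choose digits $c_1,\dots,c_\ell$ independently and uniformly from $[B]$. For $0\le k\le\ell$, let
\[
t_k=1+\sum_{h\le k}c_h(B+1)^{\ell-h},\qquad t_k^+=t_k+(B+1)^{\ell-k}.
\]
Then $t_0<t_1<\dots<t_\ell<t_k^+\le L$ for every $k$. Independently, choose $i$ uniformly from $\{0,\dots,D-1\}$, and put $k_j=i+2^j-1$ for $1\le j\le2p+1$. Each $k_j$ is less than $\ell$. The random sequence is
\[
y=(\underbrace{t_i,\dots,t_i}_{p},\ t_{k_1+1},\dots,t_{k_{2p}+1},\ \underbrace{t_\ell,\dots,t_\ell}_{p}).
\]

Fix a selector $\varphi$. For $s\le s'$, write $\langle a;s,s'\rangle$ for the tuple with $a$ entries $s$ followed by $p-a$ entries $s'$. For $0\le h<k<\ell$, define
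\begin{align*}
A(h,k)&=\max\{a:\varphi\langle a;t_h,t_{k+1}\rangle\ge t_k\},\\
A^+(h,k)&=\max\{a:\varphi\langle a;t_h,t^+_{k+1}\rangle\ge t_k\}.
\end{align*}
Both lie in $\{0,\dots,q\}$, because $a=0$ qualifies and $a=p$ does not. Monotonicity of $\varphi$ shows that $A(h,k)$ is nondecreasing in $h$, and that
\begin{equation}\label{eq:mono}
A(h,k')\le A^+(h,k)\qquad\text{for }k\le k'.
\end{equation}
Given $c_1,\dots,c_k$, the number $A^+(h,k)$ is the value that $A(h,k)$ would take if $c_{k+1}$ were increased by one. The average over $c_{k+1}$ telescopes, so
\begin{equation}\label{eq:tele}
\E[A^+(h,k)-A(h,k)]\le q/B.
\end{equation}

Fix $j\in[2p]$ and write $k=k_j$ and $k'=k_{j+1}$. Let
\[
\Delta_j=\big(A^+(k+1,k')-A(i,k')\big)+\big(A^+(i,k)-A(i,k)\big).
\]
Both brackets are nonnegative integers. Suppose $\Delta_j=0$, and put $a=A(i,k)$. By~\eqref{eq:mono},
\[
A^+(k+1,k')=A(i,k')\le A^+(i,k)=a.
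\]
Let $x$ be the window of $y$ whose $(a+1)$-st entry is $y_{p+j}=t_{k+1}$. Then
\[
\langle a;t_i,t_{k+1}\rangle\ \le\ x\ \le\ \langle a+1;t_{k+1},t^+_{k'+1}\rangle,
\]
and hence $t_k\le\varphi(x)<t_{k'}$. These intervals are disjoint for different $j$. So the windows receive at least $2p-\sum_j\Delta_j$ distinct values.

Let $\bar A_j=\E A(i,k_j)$. The pair $(k_j+1,k_{j+1})$ is the pair $(i,k_j)$ shifted by $2^j$. As $i$ is uniform on $D$ consecutive integers, $\E A(k_j+1,k_{j+1})\le\bar A_j+q2^j/D$. With~\eqref{eq:tele}, this gives
\[
\sum_{j=1}^{2p}\E\Delta_j\le\sum_{j=1}^{2p}\Big(\bar A_j-\bar A_{j+1}+\frac{q2^j}{D}+\frac{2q}{B}\Big)\le q+2.
\]
Finally, $2p-(q+2)=q$.
\end{proof}

\section{Hardness for Time-Dependent Holding Costs}\label{sec:hard}

Keep $q,n,L,X,Y$ from Section~\ref{sec:gap}. Both hardness theorems use one construction.

A \emph{network} is a bill of materials with setup costs and demands over the periods $[L]$, but without holding costs. It has distinguished \emph{sources} $\rho_1,\dots,\rho_L$, which have no components, no demand and no setup cost. Schedules of a network set up the sources in every period.

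A \emph{route} is a triple $(P,r,t)$, where $P$ is a path from $\rho_r$ to an item $v$ with $d_{vt}>0$. Its weight is $a(P)d_{vt}$. We allow $t<r$, in which case the route is never served. Let $\miss(S)$ be the total weight of the routes that $S$ does not serve.

\begin{proposition}\label{prop:net}
Assume {\rm(UG)}. For every integer $\alpha\ge1$ there are an integer $\beta=\beta(q,\alpha)\ge1$ and a polynomial-time map from \textsc{3Sat} formulas to networks with the following properties.
\begin{enumerate}
\item[(i)] All routes together weigh at most $\beta$, and those with $t<r$ weigh at most $1$.
\item[(ii)] If the formula is satisfiable, some schedule has $1\in S_v$ for all $v$, $K(S)\le6$ and $\miss(S)\le1/\alpha$.
\item[(iii)] If it is unsatisfiable, every schedule with $\miss(S)\le q$ has $K(S)\ge(q-1)/2$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, given the proposition]
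Take $\alpha=1$. Set $e_{\rho_r,r}=1$ for $2\le r\le L$, and let all other echelon costs be zero. We may assume that the sources are set up in every period, since this is free. A feasible schedule serves all routes from $\rho_1$, so (i) gives $\miss(S)-1\le H(S)\le\miss(S)$. Therefore $\OPT\le7$ for satisfiable formulas, and $\OPT\ge(q-1)/2$ for unsatisfiable ones. Given a large $T$, choose $q=\Omega(\log\log T)$ with $L\le T$, and append idle periods.
\end{proof}

\subsection{Constructing the Network}

Set
\[
\varepsilon=\frac1{n(20+4L)},\qquad N=\frac{n(L+1)|X|}{\varepsilon},\qquad M=qN,\qquad\Sigma=\{0,\dots,M-1\}.
\]
Let $Q$ be the random walk on the path $\Sigma$ that moves to each existing neighbor with probability $1/3$ and otherwise stays put. It is symmetric, irreducible and aperiodic.

Given a unique game, let $\Omega=W\times\Sigma^R$. A random point $\xi=(w,\omega)\in\Omega$ has $w$ chosen proportionally to its degree and $\omega$ uniform. We use two distributions on pairs $\xi=(w,\omega)$, $\xi'=(w',\omega')$. In both, $ww'$ is a uniformly random oriented edge, with permutation $\psi$, and $\omega$ is uniform.
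\begin{itemize}
\item[--] In a \emph{correlated pair}, each $\omega'_{\psi(i)}$ is obtained from $\omega_i$ by an independent step of $Q$.
\item[--] In a \emph{free pair}, $\omega'$ is uniform and independent of everything else.
\end{itemize}
In both cases, each of $\xi,\xi'$ is distributed as a random point.

\begin{lemma}\label{lem:mix}
There are $\eta,\gamma>0$, depending only on $q$, such that the following holds for every game of value at most $\gamma$ and all $\mathcal A,\mathcal B\subseteq\Omega$. If a correlated pair lies in $\mathcal A\times\mathcal B$ with probability at most $\eta$, then a free pair does so with probability at most $\varepsilon$.
\end{lemma}

\begin{proof}
Take $\eta_0,\kappa,k$ from Theorem~\ref{thm:dmr} for $Q$ and $\varepsilon/2$. Put $\eta=\eta_0\varepsilon/8$ and $\gamma=(\varepsilon/4)(\kappa/2k)^2$. Let $f_w$ and $g_w$ be the indicator functions of $\mathcal A$ and $\mathcal B$ on $\{w\}\times\Sigma^R$. Give $w$ the list of coordinates whose degree-$k$ influence on $f_w$ or on $g_w$ is at least $\kappa$. Each list has at most $2k/\kappa$ elements.

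Label the vertices at random from their lists, and arbitrarily if the list is empty. An edge whose permutation matches two listed labels is satisfied with probability at least $(\kappa/2k)^2$. So at most an $\varepsilon/4$ fraction of the edges have such a match.

Suppose the probability for a free pair exceeds $\varepsilon$. Then $\E f_w,\E g_{w'}\ge\varepsilon/2$ for at least an $\varepsilon/2$ fraction of the oriented edges. Theorem~\ref{thm:dmr} applies to those with no match. Hence the probability for a correlated pair is at least $\eta_0\varepsilon/4>\eta$.
\end{proof}

Decrease $\eta$ so that it is rational and $\eta\le\varepsilon/(Ln|X|)$. Put $\Lambda=q/(\varepsilon\eta^N)$. For $\xi=(w,\omega)$ and $j\in[n]$, let $\xi^j$ be obtained by subtracting $jN$ modulo $M$ from every coordinate of $\omega$. The map $\xi\mapsto\xi^j$ is a measure-preserving bijection.

\paragraph{Items}
A \emph{stage} is a word $\nu$ over $[n]$ of length $|\nu|\le N$. Besides the sources there are two kinds of items.
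\begin{itemize}
\item[--] A \emph{token} $(\nu,x,\xi)$ for every stage $\nu$, $x\in X$ and $\xi\in\Omega$. It has no setup cost, and it has demand $\Lambda\Pr[\xi]$ in period $x_q$.
\item[--] A \emph{shared item} $[\nu,y,\xi]$ for every stage with $|\nu|<N$, $y\in Y$ and $\xi\in\Omega$. It has no demand, and its setup cost is $\Pr[\xi]/(Nn^{|\nu|}|Y|)$.
\end{itemize}
A \emph{random stage} has a uniform length in $\{0,\dots,N-1\}$ and uniform letters. Then $K(S)=\E|S_{[\nu,y,\xi]}|$ for independent random $\nu$, $y$ and $\xi$.

\paragraph{Arcs}
The stages form a tree, in which $\nu$ has the children $\nu1,\dots,\nu n$ in this order. Let $o(\nu)$ be the position of $\nu$ in postorder. For an integer $\Gamma\ge2$ chosen below, put
\[
G_\nu=\Gamma^{2^{o(\nu)}},\qquad \mu_{\nu,j}=\prod_{h<j}G_{\nu h}^{-1}.
\]
We include the following arcs whenever both ends exist and the multiplicity is positive.
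\begin{tcolorbox}[colback=white]
\centering
\begin{tabular}{lll}
 & arc & multiplicity\\[2pt]
(A1) & $\rho_{x_0}\to(\nu,x,\xi)$ & $1$\\
(A2) & $(\nu,x,\xi)\to(\nu,x',\xi)$ for $x\le x'$, $x\ne x'$ & $1$\\
(A3) & $(\nu,x,\xi)\to(\nu j,x,\xi')$ & $\Pr[\xi\mid\xi']$ for a correlated pair\\
(A4) & $(\nu,y^j,\xi^j)\to[\nu,y,\xi]$ & $\mu_{\nu,j}$\\
(A5) & $[\nu,y,\xi]\to(\nu j,y^j,\xi^j)$ & $1/\mu_{\nu,j}$
\end{tabular}
\end{tcolorbox}
\noindent This digraph is acyclic. We call $j$ the \emph{slot} of an arc (A4) or (A5).

\paragraph{Types of routes}
The \emph{type} of a route is obtained by forgetting the points of $\Omega$, while keeping the kinds and slots of the arcs. The number $C$ of types depends only on $q$. If a route enters a shared item of stage $\nu$ by slot $a$ and leaves by slot $b$, this passage contributes the factor $\mu_{\nu,a}/\mu_{\nu,b}$ to $a(P)$. The \emph{gain} of a type is the product of these factors.

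Follow a type backward from a random final point. Each step determines the previous point, except for (A3), whose multiplicities are conditional probabilities. So the routes of one type have total weight $\Lambda$ times its gain. After normalization, their weights form a probability distribution under which every (A3) step is a correlated pair.

Call a type \emph{crossing} if $a>b$ in some passage. Crossing routes are the unwanted connections created by shared items.

\begin{lemma}\label{lem:cross}
Every crossing type has gain at most $1/\Gamma$.
\end{lemma}

\begin{proof}
Fix a passage with $a>b$, at stage $\nu$. Its factor is at most $1/G_{\nu b}$. Any other passage, at stage $\nu'$ with exit slot $b'$, has factor at most $\prod_{h<b'}G_{\nu'h}$. Different passages have stages of different lengths, so all these words $\nu'h$ are distinct.

Both $\nu b$ and $\nu'b'$ are prefixes of the last stage of the route. If $\nu'b'$ is shorter, then $\nu'h$ is an earlier sibling of an ancestor of $\nu b$. If it is longer, then $\nu'h$ is a proper descendant of $\nu b$. In both cases $o(\nu'h)<o(\nu b)$. The exponents $2^{o(\nu'h)}$ therefore sum to at most $2^{o(\nu b)}-1$.
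\end{proof}

Choose $\Gamma\ge2\alpha\Lambda C$, so that crossing routes weigh at most $1/(2\alpha)$ in total. Choose an integer $\beta$ at least $\Lambda C$ times the largest gain. Finally, put $\delta=1/(2\alpha\beta N)$, and build the network from the game given by (UG) for $\delta$ and $\gamma$. All these parameters, including $R$, depend only on $q$ and $\alpha$. So the construction takes polynomial time.

Along a noncrossing route the tuples $x$ of the tokens never decrease, and hence $r\le t$. This proves Proposition~\ref{prop:net}(i).

\subsection{Analyzing Satisfiable Formulas}

\begin{proof}[Proof of Proposition~\ref{prop:net}(ii)]
Fix a labeling that satisfies at least a $1-\delta$ fraction of the edges. For $\xi=(w,\omega)$, let $s(\xi)$ be the coordinate of $\omega$ at the label of $w$. Give each token the \emph{intended period}
\[
\tau(\nu,x,\xi)=x_{\lfloor(s(\xi)+|\nu|)/N\rfloor}.
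\]
The index lies in $\{0,\dots,q\}$.

Consider a shared item $[\nu,y,\xi]$, and put $s=s(\xi)$. We have $s(\xi^j)=s-jN+Mc_j$, where $c_j=\lceil(jN-s)/M\rceil$ is nondecreasing in $j$. Hence
\[
\tau_j:=\tau(\nu,y^j,\xi^j)=y_{\iota_j},\qquad\text{where }\ \iota_j=\lfloor(s+|\nu|)/N\rfloor+qc_j.
\]
The indices $\iota_j\in[4p]$ are nondecreasing and congruent modulo $q$. So $\tau_1\le\dots\le\tau_n$, and these periods take at most $\lceil4p/q\rceil\le5$ values. Set up the shared item in these periods and in period $1$. Set up all other items in every period. Then $K(S)\le6$.

Call an (A3) step \emph{consistent} if $s(\xi')\ge s(\xi)-1$. A correlated pair is consistent with probability at least $1-\delta$. We claim that every noncrossing route whose (A3) steps are consistent is served. Use period $r$ at the source $\rho_r$, the intended period at each token, and $\tau_a$ at a shared item entered by slot $a$. These periods do not decrease along (A1), (A2) and (A4). They do not decrease along a consistent (A3) step, because $|\nu|$ increases by one. For (A5) with slot $b\ge a$, we have $\tau_a\le\tau_b\le\tau(\nu b,y^b,\xi^b)$. The last period is at most $x_q=t$. This proves the claim.

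A route has at most $N$ steps of kind (A3). Therefore $\miss(S)\le1/(2\alpha)+N\delta\beta=1/\alpha$.
\end{proof}

\subsection{Analyzing Unsatisfiable Formulas}

We associate with each token the first period in which it is available with little missed weight. This period can hardly decrease from one stage to the next, so it is almost unchanged at many stages. At such a stage it yields a selector whose values are setups of the shared items.

\begin{proof}[Proof of Proposition~\ref{prop:net}(iii)]
The game has value at most $\gamma$. Let $S$ be a schedule with $\miss(S)\le q$. For an item $v$ and $0\le t\le L$, let
\[
g_v(t)=\sum_{r\in[L]}\ \sum_{P\text{ from }\rho_r\text{ to }v}a(P)\,\mathbf 1[\pi_P(t)<r].
\]
This function is nonincreasing in $t$. We have $g_{\rho_r}(t)=\mathbf 1[t<r]$, and every other item satisfies
\begin{equation}\label{eq:g}
g_v(t)=\sum_ua_{uv}\,g_u(\prev_v(t))\ge\sum_ua_{uv}\,g_u(t).
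\end{equation}
For a token $v=(\nu,x,\xi)$, let $f(\nu,x,\xi)$ be the least $t\in[L]$ with $g_v(t)<\eta^{|\nu|}$, or $L+1$ if there is none. By (A1), $g_v(0)\ge1$. So for $0\le t\le L$, we have $t<f(\nu,x,\xi)$ exactly when $g_v(t)\ge\eta^{|\nu|}$.

\medskip\noindent\textbf{Step 1. Four properties of $f$.}
\begin{enumerate}
\item[(F1)] $f(\nu,x,\xi)\ge x_0$, and $f$ is monotone in $x$.
\item[(F2)] $\Pr_\xi[f(\nu,x,\xi)>x_q]\le\varepsilon$.
\item[(F3)] For a correlated pair, $\Pr[f(\nu,x,\xi)>f(\nu j,x,\xi')]\le\eta$.
\item[(F4)] $f(\nu j,y^j,\xi^j)\ge f(\nu,y^j,\xi^j)$. If both sides equal some $t\le L$, then $t\in S_{[\nu,y,\xi]}$.
\end{enumerate}
Property (F1) follows from~\eqref{eq:g} and the arcs (A1) and (A2). For (F2), the demands of the tokens $(\nu,x,\cdot)$ contribute at least $\Lambda\eta^N\Pr[f>x_q]$ to $\miss(S)\le q$.

For (F3), fix $\xi'$ and put $t=f(\nu j,x,\xi')$. If $t=L+1$, the event is impossible. Otherwise the arcs (A3) give
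\[
\eta^{|\nu|+1}>g_{(\nu j,x,\xi')}(t)\ge\eta^{|\nu|}\Pr[f(\nu,x,\xi)>t\mid\xi'].
\]

For (F4), put $t^*=f(\nu,y^j,\xi^j)$. The multiplicities of (A4) and (A5) in slot $j$ cancel, so
\[
g_{(\nu j,y^j,\xi^j)}(t)\ge g_{(\nu,y^j,\xi^j)}(\prev_{[\nu,y,\xi]}(t)).
\]
Thus $\prev_{[\nu,y,\xi]}(t)<t^*$ implies $f(\nu j,y^j,\xi^j)>t$. Taking $t=t^*-1$ gives the inequality. If $t^*\le L$ and $t^*\notin S_{[\nu,y,\xi]}$, taking $t=t^*$ shows that it is strict.

\medskip\noindent\textbf{Step 2. Half of the stages are stable.}
Let
\[
\Delta(\nu,j,x)=\E_\xi f(\nu j,x,\xi)-\E_\xi f(\nu,x,\xi).
\]
For a random stage $\nu$ and a uniform letter $j$, the expectation of $\Delta(\nu,j,x)$ telescopes over the length of $\nu$, and is at most $(L+1)/N$. Also $\Delta(\nu,j,x)\ge-L\eta$ by (F3). Hence
\[
\E_\nu\sum_{j,x}|\Delta(\nu,j,x)|\le n|X|\Big(\frac{L+1}N+2L\eta\Big)\le3\varepsilon.
\]
Call $\nu$ \emph{stable} if $\Delta(\nu,j,x)\le6\varepsilon$ for all $j$ and $x$. A random stage is stable with probability at least $1/2$. Fix a stable stage $\nu$. It suffices to prove that $\E_{y,\xi}|S_{[\nu,y,\xi]}|\ge q-1$.

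\medskip\noindent\textbf{Step 3. The values of $f$ are setups.}
Fix $y$ and $j$. The difference of the two sides in (F4) is a nonnegative integer with mean at most $6\varepsilon$. Using (F2) to exclude the value $L+1$, we get
\begin{equation}\label{eq:in}
\Pr_\xi\big[f(\nu,y^j,\xi^j)\notin S_{[\nu,y,\xi]}\big]\le7\varepsilon.
\end{equation}

\medskip\noindent\textbf{Step 4. The values of $f$ hardly depend on $\omega$.}
Fix $x$, and put $U=f(\nu,x,\xi)$ and $U'=f(\nu1,x,\xi')$ for a \emph{free} pair. By (F3) and Lemma~\ref{lem:mix}, $\Pr[U>t\ge U']\le\varepsilon$ for each $t\in[L]$. So $\E\max\{U-U',0\}\le L\varepsilon$. Since $\E[U'-U]\le6\varepsilon$, it follows that
\[
\Pr[U\ne U']\le\E|U-U'|\le(6+2L)\varepsilon.
\]
Apply this twice, with the same edge and the same $\omega'$, but with independent strings $\omega,\tilde\omega$ at $w$. This gives
\begin{equation}\label{eq:const}
\Pr\big[f(\nu,x,(w,\omega))\ne f(\nu,x,(w,\tilde\omega))\big]\le(12+4L)\varepsilon.
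\end{equation}

\medskip\noindent\textbf{Step 5. Extracting a selector.}
Choose $y,w,\omega,\tilde\omega$ independently, and put $\xi=(w,\omega)$ and $\tilde\xi=(w,\tilde\omega)$. By (F1),
\[
\varphi(x)=\min\{x_q,f(\nu,x,\tilde\xi)\}
\]
is a selector, and it is independent of $y$. For each $j$, the string of $\xi^j$ is uniform and independent of $\tilde\xi$. So by (F2), \eqref{eq:const} and~\eqref{eq:in},
\[
\varphi(y^j)=f(\nu,y^j,\tilde\xi)=f(\nu,y^j,\xi^j)\in S_{[\nu,y,\xi]}
\]
except with probability $(20+4L)\varepsilon=1/n$. In expectation, at most one of the $n$ windows is therefore mapped outside $S_{[\nu,y,\xi]}$. Lemma~\ref{lem:gap} now gives $\E|S_{[\nu,y,\xi]}|\ge q-1$.
\end{proof}

\section{Hardness for Stationary Costs}\label{sec:stat}

Time-dependent costs were used only to make the source $\rho_r$ expensive before period $r$. We now obtain this effect from a component that is produced rarely. A schedule could defeat the effect by producing the component slightly early. To prevent this, each component supplies many networks that run on very different time scales.

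\begin{proof}[Proof of Theorem~\ref{thm:stat}]
Fix $q\ge4$ and put $m=2qL$. For $i=1,\dots,m$ in turn, define
\[
\alpha_i=4B_1\cdots B_{i-1},\qquad\beta_i=\beta(q,\alpha_i),\qquad B_i=4L\beta_i.
\]
Given a formula, let $\mathcal N_i$ be the network of Proposition~\ref{prop:net} for $\alpha_i$. Put $u_i=B_{i+1}\cdots B_m$ for $0\le i\le m$, so that $u_{i-1}=B_iu_i$. The horizon is $T=2u_0$, which depends only on $q$.

For each $z\in[L]^m$, let
\[
\tm(z)=u_0+\sum_{i=1}^mz_iu_i\ \in[T].
\]
Create a \emph{raw item} $b_z$ with no components, setup cost $L^{-m}$, and echelon holding cost $1$ in every period.

A \emph{line} in direction $i$ consists of points $z^1,\dots,z^L\in[L]^m$ that agree outside coordinate $i$ and have $z^r_i=r$. There are $mL^{m-1}$ lines. For each line in direction $i$, add a copy of $\mathcal N_i$, modified as follows.
\begin{itemize}
\item[--] Demands in period $t$ are moved to period $\tm(z^t)$.
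\item[--] The source $\rho_r$ gets the component $b_{z^r}$, with multiplicity $2/u_{i-1}$.
\item[--] Setup costs and demands are divided by the number of lines.
\item[--] All items of the copy have echelon holding cost zero.
\end{itemize}
The instance is stationary and has polynomial size. By Lemma~\ref{lem:cost}, its total cost is the setup cost of the raw items plus the average, over all lines, of the \emph{cost of the line}. The cost of a line is the undivided setup cost of its copy, plus a charge for each route $(P,r,t)$ of $\mathcal N_i$. The charge is the weight of the route times
\begin{equation}\label{eq:charge}
\frac2{u_{i-1}}\Big(\tm(z^t)-\prev_{b_{z^r}}\big(\pi_P(\tm(z^t))\big)\Big).
\end{equation}

\noindent\textbf{Case 1: The formula is satisfiable.}
Set up $b_z$ in periods $1$ and $\tm(z)$, at total cost $2$. On each line use the schedule of Proposition~\ref{prop:net}(ii), with period $t$ replaced by $\tm(z^t)$. The result is feasible. For a served route,~\eqref{eq:charge} is at most $2Lu_i/u_{i-1}\le1/\beta_i$. For any other route it is at most $2T/u_{i-1}=\alpha_i$. Each line therefore costs at most $6+1+1$, and $\OPT\le10$.

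\medskip\noindent\textbf{Case 2: The formula is unsatisfiable.}
Consider a feasible schedule of cost at most $q$. Call $z$ \emph{dirty} in direction $i$ if $b_z$ is set up in the interval
\[
(\tm(z)-u_{i-1},\ \tm(z)-u_i].
\]
For a fixed $z$ these $m$ intervals are disjoint, and on average a raw item has at most $q$ setups. So a random pair $(z,i)$ is dirty with probability at most $q/m$. A random line thus contains a point that is dirty in its direction with probability at most $Lq/m=1/2$.

Fix a line with no such point, in direction $i$. Define a schedule $S'$ of $\mathcal N_i$ by replacing each setup period $s\le\tm(z^L)$ of the copy with the least $t$ such that $s\le\tm(z^t)$. Discard later setups, and set up the sources in every period. This preserves the order of the setups and does not increase their cost.

Suppose $S'$ does not serve a route $(P,r,t)$. Then, in the original schedule,
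\[
\pi_P(\tm(z^t))\le\tm(z^r)-u_i,
\]
since otherwise the setups along $P$ would be mapped into $[r,t]$. As $z^r$ is not dirty, the raw item is produced no later than $\tm(z^r)-u_{i-1}$. Hence~\eqref{eq:charge} is at least $2(u_{i-1}-Lu_i)/u_{i-1}\ge1$.

The line therefore costs at least $K(S')+\miss(S')$, which is at least $(q-1)/2$ by Proposition~\ref{prop:net}(iii). This holds for at least half of the lines. Thus $\OPT\ge(q-1)/4$.

\medskip
The two cases differ by a factor $(q-1)/40$, and $q$ is arbitrary.
\end{proof}

The problem is sometimes stated with demand only for end items, or with all multiplicities equal to one. Both lower bounds survive these restrictions. For the first, give each item with demand a new successor that carries the demand. For the second, rescale the units of the items in topological order so that all multiplicities become integers. Then replace an arc of multiplicity $a$ by an acyclic digraph of size $O(1+\log a)$ with exactly $a$ paths. All new items have zero setup and echelon costs, so the optimum is unchanged.

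\section{Conclusion}

Under (UG), the best approximation ratio for multi-level lot sizing is $\Theta(\log\log T)$, unless NP has randomized polynomial-time algorithms. No constant ratio is possible even for stationary costs. Thus the guarantees known for constant demand, and for a single end item, do not extend to several end items with varying demand.

For stationary costs we have not determined the rate of growth, since the horizon in Section~\ref{sec:stat} is much larger than $L$. Our hard instances also need items with many components. Two questions remain.

\begin{openproblem}
Does stationary MLLS have an $o(\log\log T)$-approximation algorithm?
\end{openproblem}

\begin{openproblem}
Does MLLS have a constant factor approximation algorithm on distribution trees of arbitrary depth?
\end{openproblem}

\begin{thebibliography}{99}\small
\bibitem{AJR89} E. Arkin, D. Joneja and R. Roundy. Computational complexity of uncapacitated multi-echelon production planning problems. \emph{Oper. Res. Lett.} 8:61--66, 1989.
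\bibitem{BTV99} D. Bertsimas, C. Teo and R. Vohra. On dependent randomized rounding algorithms. \emph{Oper. Res. Lett.}, 1999.
\bibitem{BO20} T. Bosman and N. Olver. Improved approximation algorithms for inventory problems. \emph{IPCO}, 2020. arXiv:1912.00101.
\bibitem{BHG12} T. Buer, J. Homberger and H. Gehring. A collaborative ant colony metaheuristic for distributed multi-level lot-sizing. arXiv:1204.0479, 2012.
\bibitem{CFLP00} R. Carr, L. Fleischer, V. Leung and C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. \emph{SODA}, 2000.
\bibitem{CS60} A. Clark and H. Scarf. Optimal policies for a multi-echelon inventory problem. \emph{Management Sci.} 6, 1960.
\bibitem{DMR09} I. Dinur, E. Mossel and O. Regev. Conditional hardness for approximate coloring. \emph{SIAM J. Comput.} 39, 2009. arXiv:cs/0504062.
\bibitem{Kho02} S. Khot. On the power of unique 2-prover 1-round games. \emph{STOC}, 2002.
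\bibitem{KMTV11} A. Kumar, R. Manokaran, M. Tulsiani and N. Vishnoi. On LP-based approximability for strict CSPs. \emph{SODA}, 2011.
\bibitem{LRS06} R. Levi, R. Roundy and D. Shmoys. Primal-dual algorithms for deterministic inventory problems. \emph{Math. Oper. Res.} 31:267--284, 2006.
\bibitem{LRSS08} R. Levi, R. Roundy, D. Shmoys and M. Sviridenko. A constant approximation algorithm for the one-warehouse multiretailer problem. \emph{Management Sci.} 54, 2008.
\bibitem{LS93} N. Linial and M. Saks. Low diameter graph decompositions. \emph{Combinatorica} 13, 1993.
\bibitem{NS16} V. Nagarajan and C. Shi. Approximation algorithms for inventory problems with submodular or routing costs. \emph{Math. Program.} 160, 2016.
\bibitem{Ope26} OpenAI. The Unique Games Theorem. Preprint, \texttt{github.com/openai/math}, 2026.
\bibitem{RRS19} A. Rafiey, A. Rafiey and T. Santos. Toward a dichotomy for approximation of $H$-coloring. \emph{ICALP}, 2019.
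\bibitem{Rou86} R. Roundy. A 98\%-effective lot-sizing rule for a multi-product, multi-stage production/inventory system. \emph{Math. Oper. Res.} 11, 1986.
\bibitem{Rou93} R. Roundy. Efficient, effective lot sizing for multistage production systems. \emph{Oper. Res.} 41:371--385, 1993.
\bibitem{Sta18} G. Stauffer. Approximation algorithms for $k$-echelon extensions of the one warehouse multi-retailer problem. \emph{Math. Methods Oper. Res.}, 2018.
\bibitem{Sve13} O. Svensson. Hardness of vertex deletion and project scheduling. \emph{Theory of Computing} 9, 2013. arXiv:1206.3408.
\bibitem{WW58} H. Wagner and T. Whitin. Dynamic version of the economic lot size model. \emph{Management Sci.} 5, 1958.
\bibitem{Zan69} W. Zangwill. A backlogging model and a multi-echelon model of a dynamic economic lot size production system: a network approach. \emph{Management Sci.} 15, 1969.
\end{thebibliography}

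\end{document}
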